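# The area distribution of the SLE$_{8/3}$ bubble

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the law of the area enclosed by the SLE$_{8/3}$ bubble of height $1$, or equivalently by the filled Brownian bubble of height $1$. Its distribution function is a theta series of the hexagonal lattice, and its moments are expressed through the Dedekind zeta function of $\mathbb Q(\sqrt{-3})$. It is not an Airy distribution. The law follows from a formula for Brownian loops in a strip: the mass of loops enclosing area more than $a$ is a multiple of the Dirichlet heat trace, at time $a$, of a triangle with angles $\pi/6,\pi/3,\pi/2$.

## 1. Introduction and Results

The outer boundary of a planar Brownian loop is an SLE$_{8/3}$ loop, the conjectured scaling limit of self-avoiding polygons [LSW, W]. Garban and Trujillo Ferreras [GT] integrated Schramm's left-passage probability [S] and found that the filled Brownian loop of duration $1$ has mean area $\pi/5$. Beliaev and Johansson Viklund [BJV] proved the two-point formula of Simmons and Cardy [SC], and wrote the second moment of the area of the bubble of radius $1$ as a multiple integral. Prompted by predictions for polygons of fixed length (see [R]), they asked whether the area of a suitably normalized bubble is Airy distributed. Their two-point function was later transferred to the Brownian loop measure in [HWZ].

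We show that the whole distribution can be computed when the size of the bubble is measured by its height. If $\mathcal A$ is the area of the bubble of height $1$, then
$$\mathbb P\{\mathcal A>a\}=\frac{12}{5}\sum_{m>n\ge1}(2u_{mn}^2-5u_{mn}+1)\,e^{-u_{mn}},\qquad u_{mn}=\frac{\pi^2(m^2+mn+n^2)}{3\sqrt3}\,a ;$$
see Theorem 4.1. This gives all moments and both tails, and it places the value $\pi/5$ in an explicit one-parameter family of joint moments of the area and height of the Brownian loop. The underlying result is Theorem 3.1, on loops in a strip. We do not obtain the law at fixed radius, and we make no claim about fixed length.

The proof has three parts. First, we express the $k$-point function of the loop measure as a derivative of a Coulomb gas integral. The idea of using twist fields for this is due to Gamsa and Cardy [GC] and Simmons and Cardy [SC], and the integrals are those of Dubédat [D]. The area moments then become Taylor coefficients of a formal ground state energy.

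Second, we construct a family of operators commuting with the corresponding Hamiltonian. That this perturbation should be integrable goes back to Zamolodchikov [Z], and our operators are boundary analogues of the ordered exponentials of [BLZ]. We extract them algebraically from the transfer matrix of the dilute $A_2^{(2)}$ loop model [YB, BMS]. Their eigenvalue satisfies a first-order deformation of the cubic equation found for site percolation in [MKP].

Third, estimates from percolation and Hardy spaces single out one solution of this equation and recover the moments from its asymptotics. No assumption about the Bethe ansatz or about scaling limits of spectra is made.

## 2. $k$-Point Function

Let $\mu$ be the Brownian loop measure. Let $\mu_x^{\rm bub}$ be the bubble measure at $x\in\mathbb R$, normalized to give mass $1$ to bubbles reaching distance $1$ [LW]. If $P_\epsilon$ is the law of the region cut off by SLE$_{8/3}$ from $0$ to $\epsilon$, then $\epsilon^{-2}P_\epsilon\to\frac58\mu_0^{\rm bub}$ as measures on filled sets ([LSW, §7], [BJV, §3.1]). Write $W(z_1,\dots,z_k)$ for the $\mu$-mass of loops in $\mathbb H$ whose filling contains all the $z_j$.

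Throughout, $\delta$ is a small parameter, a dot denotes $\partial_\delta$ at $\delta=0$, and
$$\eta=\frac\pi3+\delta,\qquad \theta=1-\frac{2\eta}{\pi},\qquad h=\frac{3\theta-1}2=-\frac{3\delta}\pi,\qquad \beta=-2\cos4\eta .$$
For points $y_1,\dots,y_{2k}$ put
$$\omega=\Big(\frac{\beta\,\Gamma(2-4\theta)}{\Gamma(1-2\theta)^2}\Big)^k\prod_{i<j}(y_j-y_i)^{\theta}\prod_{a,i}(u_a-y_i)^{-2\theta}\prod_{a<b}(u_b-u_a)^{4\theta}\,du_1\cdots du_k .$$
If each $y_i$ has charge $1$ and each $u_a$ has charge $-2$, every exponent is $\theta$ times a product of charges.

For real $y_1<\dots<y_{2k}$ and a planar pairing $\alpha$, let $F_\alpha$ be the integral of $\omega$ over disjoint arcs realizing $\alpha$, with the branch chosen as in [FLPW]. By [FLPW, §1],
$$F_\alpha=\sum_{\alpha'}\beta^{\ell(\alpha,\alpha')}Z_{\alpha'}. \tag{2.1}$$
Here $\ell(\alpha,\alpha')$ counts the loops formed by the two pairings, and the $Z_{\alpha'}$ are the pure partition functions of SLE$_{2/\theta}$. They are real, real-analytic in $\delta$, and Möbius covariant with weight $h$. At $\delta=0$ they are the limiting connection probabilities of critical site percolation with alternating boundary colors [LPW, Theorem B.1]. Hence $F_\alpha\equiv1$ at $\delta=0$.

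**Lemma 2.1.** *Let the $y_i$ lie in the closed unit disc, at mutual distances at least $d$, and let each $u_a$ run over a segment or circular arc in that disc. For small complex $\delta$ we have $\int|\omega|\le Cd^{-C|\delta|}$, with $C=C(k)$.*

*Proof.* For $j\ge0$, partition the $3k$ points into clusters by joining points at distance at most $2^{-j}$, and fix this sequence of partitions. It determines all mutual distances up to constants. Placing the $u_a$ one at a time bounds the measure of the set on which it occurs.

At $\delta=0$, this shows that the sequence contributes at most a constant times the product of $2^{-e}$ over all scales and clusters. For a cluster with $m$ points $y_i$ and $p$ points $u_a$,
$$e=\tfrac16(m-2p)(m-2p-1)-1_{\{m=0\}}.$$
Thus $e\ge1/3$, unless $p=\lfloor m/2\rfloor$ or the cluster is a single $u_a$, when $e=0$.

Outside a bounded number of scales determined by the $y_i$, the induced partition of the $y_i$ does not change. Between two such scales, nested partitions of cost zero coincide. So every scale at which the partition changes is joined to an exceptional scale, or to $0$, by a run of scales of positive cost. The sum over sequences is therefore bounded by a product of geometric series. For $\delta\neq0$ each $e$ changes by $O(\delta)$, and below scale $d$ the clusters of cost zero are singletons. ∎

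For $z_1,\dots,z_k\in\mathbb H$ take $\{y_i\}=\{z_j,\bar z_j\}$, let $u_j$ run over $[\bar z_j,z_j]$, and call the integral $F(z)$. We choose the branch for which $\omega$ becomes a product of positive measures when the segments are far apart.

Nothing changes when one segment passes across a shorter one. Indeed, the difference between passing on the left and on the right is an integral in which a variable $u'$ encircles the shorter segment, whose variable is $u$. After collapsing the contour, the jump of the integrand is $\operatorname{sgn}\operatorname{Im}(u'-u)$ times a symmetric function, so it integrates to zero. This remains true if a symmetric polynomial in the $u_a$ is inserted. Thus $F(z)$ is single-valued and analytic for distinct $z_j$. Up to a constant phase it is a continuation of an $F_\alpha$, so it is Möbius covariant and equals $1$ at $\delta=0$.

**Theorem 2.2.** *(a) For chordal SLE$_{8/3}$ from $x$ to $\infty$, let $\sigma_j=1$ if $z_j$ lies to the left of the curve and $\sigma_j=-1$ otherwise. With $\delta=0$,*
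$$\mathbb E\prod_j\sigma_j=C(x;z):=\int\omega\,\prod_j\frac{x-u_j}{|x-z_j|}.$$
*(b) For $k\ge2$ and points with distinct real parts,*
$$G(z):=\sum_{I\subset\{1,\dots,k\}}(-1)^{|I|}\dot F(z_I)=-\frac{15}{\pi}\,2^k\,W(z).$$

*Proof.* For every $\delta$, the operator
$$4\theta\,\partial_x^2+\sum_i\Big(\frac{2}{y_i-x}\partial_{y_i}-\frac{2h}{(y_i-x)^2}\Big) \tag{2.2}$$
sends the integrand $\Pi$ of $C$ to $-\sum_a\partial_{u_a}\big(2\Pi/(u_a-x)\big)$. Replacing the segments by Pochhammer contours, we see that it annihilates $C$.

At $\delta=0$ this is the generator of SLE$_{8/3}$. Since $|x-u_j|\le|x-z_j|$, Lemma 2.1 and scaling show that $C$ gives a bounded martingale. By [S, Lemma 3], each factor $(x-u_j)/|x-z_j|$ tends to $\sigma_j$ along the flow, uniformly on its segment. As $\int\omega=1$, this proves (a).

For (b), expand $C=F+C_1/x+C_2/x^2+\cdots$ as $x\to+\infty$, and put $L_n=\sum_i(y_i^{n+1}\partial_{y_i}+(n+1)hy_i^n)$. Covariance gives $L_{-1}C_{m+1}=L_0C_m=mC_m$ and $L_1F=0$. The orders $x^{-3}$ and $x^{-4}$ in (2.2) then give $C_1=0$ and $8hC_2=L_2F$.

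Let $\delta\to0$ and take the alternating sum over $I$. By (a), the alternating sum of the $C(x;z_I)$ is $2^k$ times the probability that all the $z_j$ are to the right of the curve. The map $z\mapsto-1/z$ turns the curve into a bubble with $\epsilon=1/x$. Since $G$ is Möbius invariant, we obtain, for every real $x$,
$$\sum_i\frac{\partial_{y_i}G}{y_i-x}=\frac{15}{\pi}\,2^k\,\mu^{\rm bub}_x\{\text{the filling contains all }z_j\}. \tag{2.3}$$

Choose $x$ separating the real parts into two nonempty groups, and let $g_t(z)=x+\sqrt{(z-x)^2+4t}$. Every loop counted by $W$ meets the vertical ray above $x$. By [LW, §4],
$$W(z)=2\int_0^\infty\mu_x^{\rm bub}\{\text{the filling contains all }g_t(z_j)\}\,dt .$$
As $t\to\infty$ the two groups separate while their shapes converge. Each is neutral, so $F$ factorizes, uniformly in small complex $\delta$. Hence $G(g_t(z))\to0$, and integrating (2.3) along the flow proves (b). ∎

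## 3. Area Distribution in a Strip

Let $\nu_L$ be the restriction of $\mu$ to loops in $\{0<\operatorname{Im}z<L\}$ whose leftmost point has real part in $[0,1]$. Area always means the area of the filling.

**Theorem 3.1.** *For all $L,a>0$,*
$$\nu_L\{\mathrm{Area}>a\}=\frac{\pi}{5L}\sum_{m>n\ge1}\exp\Big(-\frac{\pi^2(m^2+mn+n^2)\,a}{3\sqrt3\,L^2}\Big).$$

*Remark.* Up to a common factor, the numbers $m^2+mn+n^2$ with $m>n\ge1$ are the Dirichlet eigenvalues of the triangle with angles $\pi/6,\pi/3,\pi/2$.

By scaling we may take $L=\pi$. Put $m_k=\int\mathrm{Area}^k\,d\nu_\pi$ and
$$Z(s)=\sum_{m>n\ge1}(m^2+mn+n^2)^{-s}.$$
We will prove that
$$m_k=\tfrac15\,k!\,(3\sqrt3)^kZ(k)\qquad(k\ge4). \tag{3.1}$$
This suffices, because it shows that the measure $a^4\nu_\pi\{\mathrm{Area}\in da\}$ has an exponential moment and is determined by its moments. All series in the parameters $g,r,\gamma$ below are formal.

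### 3.1. Diagrams on the circle

A *diagram* is a finite set of points of $\mathbb R/2\pi\mathbb Z$, joined in pairs by strands in the disc, with over- and undercrossings. We reduce diagrams to planar pairings by Kauffman's rules. A closed loop has weight $\beta$. A crossing whose upper strand moves to the left as it approaches the boundary equals
$$\mathsf a\cdot1+\mathsf a^{-1}e,\qquad \mathsf a=e^{-i\pi\theta}=-e^{2i\eta},$$
where $e$ is the Temperley–Lieb generator. Transferring $F_\alpha$ to the angular coordinate by covariance, and extending linearly, defines $F(a)$ for each diagram $a$. At $\delta=0$ we have $F(a)=1$. Write $ab$ for $a$ laid on top of $b$, and $\tau_s$ for rotation by $s$.

**Lemma 3.2.** *The function $F(a\,\tau_sb)$ is the boundary value of a function of $\zeta=e^{is}$ in the Hardy space $H^2$, locally uniformly in $\delta$. This function is obtained by multiplying the points $e^{iy}$ of $b$ by $\zeta$, and it equals $F(a)F(b)$ at $\zeta=0$. The same holds for several layers.*

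*Proof.* We first check that a half-turn of two neighboring points acts on the $F_\alpha$ as a crossing. By continuity we may assume that $\theta$ is irrational. Every function in the span of the $F_\alpha$ is a sum of two Frobenius series in $y_{i+1}-y_i$, with exponents $-2h$ and $\theta$ [FK]. By the null-state equations, each series is determined by its leading coefficient.

If $\alpha$ links $i$ to $i+1$, then $F_\alpha$ has only the first series. If it does not, then $Z_\alpha$ has only the second. These functions span the space. A clockwise half-turn multiplies them by $e^{2\pi ih}=\mathsf a+\mathsf a^{-1}\beta$ and by $\mathsf a$ respectively, and by (2.1), $e$ acts on them by $\beta$ and $0$. This proves the claim.

Now start with the two layers side by side, and move $b$ into position along a smaller concentric circle. By the claim, the result tends to $F(a\,\tau_sb)$ as the radii merge. It is an integral of $\omega$ with each layer's contours on its own circle, and it is periodic in $s$. Lemma 2.1 gives the $H^2$ bound. The inner layer is neutral, so it decouples as $\zeta\to0$. ∎

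Let $[a,\alpha]$ be the Kauffman bracket of $a$ closed up by the pairing $\alpha$. Differentiating (2.1) gives
$$\dot F(a)=\mathcal U+\mathbb E\,\partial_\delta[a,\alpha]\big|_{\delta=0}, \tag{3.2}$$
where $\alpha$ is the random percolation pairing. The term $\mathcal U=\sum_\alpha\dot Z_\alpha$ is real and depends only on the points.

**Lemma 3.3.** *(a) If $a\,\tau_sb$ has at most $c$ crossings for all $s$, then*
$$\|\dot F(a\,\tau_sb)-\dot F(a)-\dot F(b)\|_{L^2(ds)}\le C(c),$$
*whatever the number of points.*

*(b) If $a$ has $N$ independent uniform points and at most $c$ crossings, then $\mathbb E|\dot F(a)|\le C(c)(1+N^2)$.*

*Proof.* The loop counts of the $2^c$ resolutions of a bracket differ by at most $c$, and their coefficients sum to $1$ at $\delta=0$. So $\partial_\delta[a,\alpha]$ is $\dot\beta$ times one of these counts, plus $O_c(1)$. In particular
$$|\operatorname{Im}\dot F(a)|\le C(c),\qquad \dot F(a)=\mathcal U+O_c(1+N). \tag{3.3}$$
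The function in (a) lies in $H^2$ and vanishes at $0$, so its real and imaginary parts have the same norm. This proves (a).

Apply (a) with $a$ a pairing of nearest neighbors and $b$ a uniform chord. By (3.3), adding two uniform points changes $\mathcal U$ by $O(N)$ in mean. This proves (b). ∎

### 3.2. Moments as an eigenvalue

We now allow integrals of diagrams. All those below have bounded densities on polytopes, on which the difference of any two points is a nonconstant affine function. So $F$ and $\dot F$ extend to them by Lemma 2.1. Write $b\equiv0$ if $F(ab)=0$ for all $a$.

By Lemma 3.2, the average of $b$ over rotations is $\equiv F(b)\cdot1$, where $1$ is the empty diagram. The operator
$$Jb=\frac{i}{2\pi}\int_0^{2\pi}(s-\pi)\,\tau_sb\,ds$$
kills the zeroth Fourier mode and divides the $n$th by $n$.

Let $c_y$ be the chord joining $\pm y$. Put $V=\int_0^\pi\tau_yc_y\,dy$, which is half the integral of all chords from the point $0$. Define $U(s)$ by $U'=ig(\tau_sV)U$ and $U(0)=1$. The recursion
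$$\Omega=1+Jb,\qquad b=(gV+E)\Omega,\qquad E=-gF(V\Omega) \tag{3.4}$$
gives power series in $g$ with $F(\Omega)=1$ and
$$U(s)\Omega\equiv e^{-iEs}\,\tau_s\Omega . \tag{3.5}$$
Comparing lowest orders shows that $E=\sum E_kg^k$ is the only eigenvalue with an eigenvector of the form $1+O(g)$. It also shows that every solution of (3.5) is a scalar multiple of $\Omega$, since a rotation invariant element is a multiple of $1$.

**Lemma 3.4.** *For $k\ge2$, we have $\dot E_k=\dfrac{15}{\pi}\,\dfrac{(-2)^k m_k}{k!}$.*

*Proof.* The chords $\tau_sc_y$ and $\tau_{s'}c_{y'}$ are nested, and so commute, when $|s-s'|<|y-y'|$. Consider the ordered exponential of $ig\,\tau_sc_y$ over a region of the strip $0<y<\pi$. It therefore factorizes when the region is cut along a line $s=\text{const}$ or $s-y=\text{const}$.

It follows that the exponential over the triangle $0<s<y$ carries solutions of (3.5) for $S=\int_0^\pi c_y\,dy$ to solutions for $V$. So $S$ and $V$ have the same $E$.

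Continue (3.5) for $S$ to $s=-iT$, apply $F$, take logarithms, and let $T\to\infty$. This gives the linked cluster expansion: $-k!\,E_k$ is the integral, per unit length of the strip, of the $k$th cumulant of the functions
$$F(z_I)\prod_{j\in I}|z_j|^{2h},\qquad z_j=e^{t_j+iy_j}.$$
By Lemma 3.2 the cumulant is holomorphic in the ratios of consecutive radii and vanishes when one ratio is zero. With Lemma 2.1, this justifies the limit and differentiation in $\delta$. All the functions equal $1$ at $\delta=0$, so the derivative of the cumulant is $(-1)^kG$. Now apply Theorem 2.2(b). ∎

### 3.3. A lattice transfer matrix

Consider $N$ sites, each vacant or joined to another by noncrossing arcs, with loop weight $\beta$. The operator $\check R_j(u)$ acts on sites $j,j+1$ with the following weights.

| Action | Weight |
|---|---|
| both sites stay vacant | $\sin2\eta\sin3\eta+\sin u\sin(3\eta-u)$ |
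| one strand stays in place | $\sin2\eta\sin(3\eta-u)$ |
| one strand moves to the other site | $\sin u\sin(3\eta-u)$ |
| an arc is created or annihilated | $\sin2\eta\sin u$ |
| two strands stay in place | $\sin(2\eta-u)\sin(3\eta-u)$ |
| two strands are reconnected by $e$ | $-\sin u\sin(\eta-u)$ |

The operator $K_j(u)$ multiplies a vacant site by $\sin(\frac{3\eta}2+u)$ and an occupied one by $\sin(\frac{3\eta}2-u)$. For generic $\xi_1,\dots,\xi_N$ and $u=w+\frac{3\eta}2$, set
$$D(w)=-\operatorname{tr}_{N+1}\big[K_{N+1}(3\eta-u)\check R_N(u-\xi_N)\cdots\check R_1(u-\xi_1)K_1(u)\check R_1(u+\xi_1)\cdots\check R_N(u+\xi_N)\big],$$
where the trace closes up the auxiliary site. This is Sklyanin's double-row matrix [Sk] for the dilute $A_2^{(2)}$ model, with the boundary conditions called SS in [BMS]. We use the following known facts ([YB], [BMS, §§3–5]).

**(D1)** The $D(w)$ commute and are polynomials of degree at most $2N+1$ in $\cos 2w$. By the Yang–Baxter and reflection equations,
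$$M=K_1(\xi_N)\check R_1(\xi_1+\xi_N)\cdots\check R_{N-1}(\xi_{N-1}+\xi_N)K_N(\xi_N)$$
intertwines $D(w;\xi_1,\dots,\xi_N)$ with $D(w;\xi_N,\xi_1,\dots,\xi_{N-1})$.

**(D2)** Let $\xi=\pm\xi_a$. In the dilute Temperley–Lieb algebra, $D(\frac{3\eta}2)$, $D(\frac{3\eta}2+\frac\pi2)$ and $D(\xi-\frac{3\eta}2)D(\xi+\frac{3\eta}2)$ are scalars. Moreover $D(\xi-\frac{3\eta}2)D(\xi+\frac\eta2)$ is a scalar multiple of $D(\xi-\frac\eta2)$. The last two statements are the first fusion relations, evaluated at an inhomogeneity.

**(D3)** Let $f(w)=\prod_a\sin(w-\xi_a)\sin(w+\xi_a)$. On the one-dimensional module with $N$ through-lines, $D(w)=A(w)+B(w)+A(-w)$, where
$$A(w)=-\frac{\sin(2w-3\eta)}{\sin(2w+\eta)}\tan w\,\cos(w+\eta)\sin(w-\eta)\,f(w-\tfrac\eta2)f(w-\tfrac{3\eta}2),$$
$$B(w)=\prod_\pm\frac{\sin(2w\pm3\eta)}{\sin(2w\pm\eta)}\sin(w\pm\eta)\,f(w\pm\tfrac{3\eta}2).$$

Put
$$P(v)=\frac{\sin(2v+2\eta)\cos(v+\frac\eta2)}{\sin(2v+4\eta)\sin(v+\frac{3\eta}2)f(v+2\eta)},\qquad Y_\xi=\frac{D(\xi-\frac{3\eta}2)}{A(\xi-\frac{3\eta}2)} .$$
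One checks directly that
$$\Lambda(v):=P(v)A(-v-\tfrac\eta2)=P(-v)B(v-\tfrac\eta2). \tag{3.6}$$
The scalars in (D2) can be read off from (D3), which gives
$$Y_\xi Y_{-\xi}=1,\qquad Y_\xi P(\xi)D(\xi+\tfrac\eta2)=P(-\xi)D(\xi-\tfrac\eta2). \tag{3.7}$$
Since $D(\xi-\frac{3\eta}2)$ contains the factor $\check R(0)=\sin2\eta\sin3\eta$, the operator $Y_\xi$ is regular at $\delta=0$.

**Lemma 3.5.** *For small $\delta\ne0$ and each joint eigenvalue $D(w)$, there is a nonzero polynomial $Q$ in $\cos2v$, of degree at most $2N+1$, such that*
$$\mathcal G(v)=P(v)\big[D(v+\tfrac\eta2)Q(v+\eta)-A(v+\tfrac\eta2)Q(v+3\eta)\big]$$
*is even.*

*Proof.* By (3.6), $\mathcal G$ is even for the eigenvalue in (D3) and $Q=1$. In general we impose $2N+1$ linear conditions on the $2N+2$ coefficients of $Q$.

The poles at $\sin(2v+4\eta)=0$ cancel by (D2). One condition removes the pole at $v=-\frac{3\eta}2$. The pole at $v=\xi-2\eta$ is removed by $Q(\xi+\eta)=Y_\xi Q(\xi-\eta)$, and by (3.7) this is the same condition for $\xi$ and $-\xi$. After these $N+1$ conditions, $(\mathcal G(v)-\mathcal G(-v))/\sin2v$ is a polynomial of degree at most $3N+1$ in $\cos2v$.

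This polynomial vanishes at $v=\xi_a$ by (3.7). It vanishes at $v=\eta$ and $v=\eta+\frac\pi2$, because there it involves only one value of $Q$ and a scalar value of $D$, and it vanishes in the case (D3). It vanishes at $v=\xi+\eta$ exactly when
$$Y_{-\xi}\Lambda(-\xi)Q(\xi+2\eta)+\Lambda(\xi)Q(\xi-2\eta)=P(\xi)D(\xi+\tfrac\eta2)Q(\xi).$$
Multiplication by $Y_\xi$ turns this into the condition for $-\xi$. So $N$ further conditions bring the number of zeros to $3N+2$. ∎

From now on $x_a=e^{i\xi_a}$ is small. Put $v_j=v+2\pi j/3$ and $f_j=f(v_j)$, with indices modulo $3$, and
$$\hat D_j=\frac{D(v_j+\frac\pi2)}{f_j\cos^2v_j},\qquad T_j=\frac{\hat D_j}{\sqrt{f_{j+1}f_{j+2}}} .$$

At $\delta=0$, the sum of coefficients is a left eigenvector of $D$. Indeed, after division by $\sin u$, a face has total weight $\sin u$ if the auxiliary occupation is unchanged and $\sqrt3/2$ if it changes. The eigenvalue of $\hat D_0$ is therefore $\Pi_++\Pi_-$, where
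$$\Pi_\pm(v)=\prod_a\Big(\sin(v-\xi_a)\pm\tfrac{\sqrt3}2\Big)\Big(\sin(v+\xi_a)\pm\tfrac{\sqrt3}2\Big).$$
We have $\Pi_+\Pi_-=f_1f_2$ and $\prod_j\Pi_\pm(v_j)=f_0f_1f_2$. So the eigenvalue of $T_j$ is $2\cosh X_j$, where $X_j=X(v_j)$ and $X_0+X_1+X_2=0$. Write $s_j=\sinh X_j$ and $c_j=\coth X_j$, let a prime denote $\partial_v$, and put
$$\Sigma=\frac12\sum_jc_j\Big(c_{j+2}X_{j+2}'-c_{j+1}X_{j+1}'+\frac3{\sin2v_{j+1}}-\frac3{\sin2v_{j+2}}\Big). \tag{3.8}$$

**Lemma 3.6.** *The operator $\mathcal C=\delta^{-1}(T_0^2+T_1^2+T_2^2-T_0T_1T_2-4)$ is regular at $\delta=0$. There, its eigenvalue on the sum of coefficients is $8s_0s_1s_2\Sigma$, modulo the ideal $(x_1^2,\dots,x_N^2)$.*

*Proof.* The first assertion is the cubic equation of [MKP], and we include a short proof. At $\delta=0$,
$$\sum_j f_j\hat D_j^2-\hat D_0\hat D_1\hat D_2-4f_0f_1f_2$$
is a polynomial of degree at most $N$ in $\cos6v$. It vanishes at $v=0$, where $\hat D_0=2f_1$ and $\hat D_1=\hat D_2$.

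At $v=\xi_a=\xi$, put $Y=Y_\xi\sin(\xi+\frac\pi3)/\sin(\xi-\frac\pi3)$. Then (3.7) gives $\hat D_2=-Y\hat D_1$. The first order in $\delta$ of $D(\xi-\frac{3\eta}2)-D(\xi+\frac{3\eta}2)$ gives $\hat D_0=-f_2Y-f_1Y^{-1}$. So the polynomial also vanishes at these $N$ points, and it is zero.

For the second assertion, choose joint eigenvalues of $D$ and $\mathcal C$, along a sequence $\delta\to0$, that converge to the given ones. Normalize the polynomials of Lemma 3.5 so that a subsequence has a nonzero limit, and put $q=\sqrt f\,Q\sin v$ and $q_j=q(v_j)$.

Multiply $\mathcal G(v)=\mathcal G(-v)$ by $\cos v/\big(\sqrt{f(v)}\sin(v+\frac\eta2)\sin(v-\frac\eta2)\big)$. Apart from factors $1+\delta\,O(f'/f)$, the terms containing $q(v\pm\eta)$ and $q(v\pm3\eta)$ have coefficients $p_1(\pm v)$ and $p_3(\pm v)$, where
$$p_1=\frac{\cos v\cos(v+\eta)\sin(2v+\eta)}{\sin(2v+4\eta)\sin(v+\frac{3\eta}2)\sin(v-\frac\eta2)},\qquad p_3=\frac{\cos v\sin(2v-2\eta)\cot(v+\frac{3\eta}2)}{\sin(2v+4\eta)\sin(v+3\eta)} .$$
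Both equal $1$ at $\delta=0$. With $k_j=\cot2v_j$,
$$\dot p_1=\tfrac32(\tan v_0-\tan v_2)-3k_1,\qquad \dot p_3=-6k_1-3k_0 .$$
The equation becomes
$$2q_0+T_2q_1+T_1q_2=-\delta\,\varepsilon_0+o(\delta),$$
together with its cyclic shifts. Since $f'/f\in(x_1^2,\dots,x_N^2)$, we may omit the terms containing it and take
$$\varepsilon_0=\tfrac12(T_1'q_2-T_2'q_1)+T_1q_2'-T_2q_1'+\dot p_1(v)T_1q_2+\dot p_1(-v)T_2q_1+6(k_2-k_1)q_0 .$$

The matrix of this system has determinant $-2\delta\,\mathcal C$, and its adjugate tends to $(-4s_is_j)_{ij}$. Hence in the limit $q_j=\varrho s_j$ for a function $\varrho(v)$, and $\mathcal C=-2\varrho^{-1}\sum_j s_j\varepsilon_j$. The terms with $\varrho'$ and $T_j'$ cancel in this sum, leaving
$$\mathcal C=-2\sum_{\rm cyc}\Big[T_0\big(s_1's_2-s_1s_2'+3s_1s_2(\tan v_2-\tan v_1)\big)+6(k_2-k_1)s_0^2\Big].$$
Using $s_0=-s_1s_2(c_1+c_2)$ and $\tan v+\cot2v=1/\sin2v$, this is $8s_0s_1s_2\Sigma$. ∎

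### 3.4. Back to the circle

Expand $T_0$ in the variables $x_a$. When $x_a=0$, the auxiliary strand passes over site $a$ in both rows, with the crossing of §3.1. The term linear in $x_a$ changes the occupation of that site.

So the coefficient of $\prod_{a\in I}x_a$ acts on a state that is vacant on $I$ by laying a fixed combination of diagrams on top of it. For a family of operators $O$ with this property, call that combination $O^{(|I|)}$, and define
$$\widetilde O=\sum_N r^N\int_{0<y_1<\dots<y_N<2\pi}O^{(N)}(y_1,\dots,y_N)\,dy .$$
By the Leibniz rule, the map $O\mapsto\widetilde O$ is multiplicative. Let $\mathcal T=\widetilde{T_0}$, and put
$$\lambda=2\sqrt3\pi ire^{-iv},\qquad \lambda_*=-2\sqrt3\pi ire^{iv},\qquad \gamma=\lambda\lambda_*=12\pi^2r^2,\qquad X=\lambda+\lambda_*=4\sqrt3\pi r\sin v .$$

At $\delta=0$, $\mathcal T$ has a simple description. A closed track runs along $(0,2\pi)$ and back, in an inner and an outer row. It switches between vacant and occupied at each marked point, where its strand ends on the circle. Points on the outer row have intensity $\lambda/2\pi$, and points on the inner row have intensity $\lambda_*/2\pi$. For general $\delta$ these weights are analytic in $\delta$, and the two ends of the track contribute a power series in $\lambda_*/\lambda$.

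**Proposition 3.7.** *Let $g=4r^2\sin2\eta$. Then $\mathcal T\Omega\equiv t\,\Omega$, where $t(v)=F(\mathcal T\Omega)$. At $\delta=0$ we have $t=2\cosh X$. The derivative $\dot t$ is a power series in $X^2$ and $\gamma$, and its value at $X=0$ does not depend on $\gamma$. The function $\phi=\dot t/(2\sinh X)$ satisfies*
$$\phi(v_0)+\phi(v_1)+\phi(v_2)=\Sigma, \tag{3.9}$$
*where $\Sigma$ is given by (3.8) with $X=4\sqrt3\pi r\sin v$.*

*Proof.* Normalize $M$ by its weight on vacant sites. To leading order, $K(\xi_N)$ multiplies an occupied site by $-e^{3i\eta}$. The two factors $K$ thus cancel the curl $e^{-6i\eta}$ of the moving strand. The face $\check R(\xi_a+\xi_N)$ creates an arc with weight $2i\sin2\eta\,e^{-3i\eta}x_ax_N$.

So, on the states that matter, $M$ is the cyclic shift plus $-2i\sin2\eta\sum_ax_ax_N$ times the arc from $a$ to the moved site, laid on top. The multilinear part of the intertwining relation in (D1), once integrated, is
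$$\partial_s\,\tau_s\mathcal T=ig\,[\tau_sV,\tau_s\mathcal T].$$
Hence $(\tau_s\mathcal T)U(s)=U(s)\mathcal T$. So $\mathcal T\Omega$ solves (3.5) and is a multiple of $\Omega$.

At $\delta=0$, $F$ is the sum of coefficients. Thus $F(\widetilde O\Omega)=F(\widetilde O)$ is obtained from the lattice eigenvalue by killing the $x_a^2$ and replacing $\sum x_a$ by $2\pi r$. This turns the lattice function $X$ into $4\sqrt3\pi r\sin v$, and gives $t=2\cosh X$.

By multiplicativity,
$$\sum_jt(v_j)^2-\prod_jt(v_j)-4=\delta\,F(\widetilde{\mathcal C}\Omega).$$
The derivative of the left side is $8s_0s_1s_2\sum_j\phi(v_j)$, so Lemma 3.6 gives (3.9).

Finally, the coefficient of $r^N$ in $t\cos^2v$ is an even, $\pi$-periodic trigonometric polynomial of degree at most $N+2$. It is $O(\delta^2)$ where $\cos v=0$, since both boundary operators are $O(\delta)$ there. So $\dot t$ is a power series in $X^2$ and $\gamma$. By (D2), $t(3\delta/2)$ does not depend on $r$. Since $t$ is even, neither does $\dot t(0)$. ∎

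### 3.5. Asymptotics

**Proposition 3.8.** *Write $\dot t=\sum_k\gamma^k\,\dot t_k(X)$. Each $\dot t_k$ is entire, and $|\dot t_k(X)|\le C_k(1+|X|)^2e^{|X|}$. For $k\ge4$,*
$$\lim_{X\to+\infty}Xe^{-X}\,\dot t_k(X)=-2\sqrt3\,\pi\,(2\sqrt3\pi^2)^{-k}\dot E_k .$$

*Proof.* We first expand in $\gamma$ at fixed $\lambda$, with $|\lambda|\ge1$. At $\delta=0$, $F$ vanishes on every product containing a factor $Jb$. So by (3.4),
$$\dot t=\partial_\delta F(\mathcal T)\big|_{\delta=0}+\sum_{n\ge0}\dot F(\mathcal T_n\,Jb).$$
Here $b$ is taken at $\delta=0$, and $\mathcal T_n$ is the part of $\mathcal T|_{\delta=0}$ with $n$ inner points.

A diagram with $n$ inner points has at most $n$ crossings, and each endpoint of a lower layer adds at most two. By Lemma 3.3(b), the coefficient of $\gamma^k$ in the first term is $O(|\lambda|^{2-k}e^{|\lambda|})$. By Lemma 3.3(a), each coefficient of the $n$th summand is $O(|\lambda|^{-n}e^{|\lambda|})$. The summand $n=0$ vanishes, since $\mathcal T_0$ is rotation invariant.

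We claim that, order by order, as $\lambda\to+\infty$,
$$\frac{\dot F(\mathcal T_1Jb)}{2\lambda_*\sinh\lambda}-\frac{\dot F(\mathcal T_0VJb)}{2\pi\cosh\lambda}\longrightarrow0 . \tag{3.10}$$
Both $\mathcal T_1/(2\lambda_*\sinh\lambda)$ and $\mathcal T_0V/(2\pi\cosh\lambda)$ are probability measures on diagrams. In each, a chord runs from a uniform point towards $0$, and the outer row follows a two-state Markov chain of rate $\lambda/2\pi$. The end states of the chain are conditioned to differ in the first case and to agree in the second. We can therefore couple samples $a_1,a_2$ so that, with probability $1-o(1)$, they agree outside the $\lambda^{-1/2}$-neighborhood of $0$.

Fix a diagram $b_0$ occurring in $b$, and put $\psi(s)=\dot F(a_1\tau_sb_0)-\dot F(a_2\tau_sb_0)$. It lies in $H^2$, and $\operatorname{Im}\psi$ is bounded by (3.3). Since $J$ kills constants, it suffices to show that $\operatorname{Im}\psi(s)$ is close, in probability over $(a_1,a_2,s)$, to a quantity independent of $s$.

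We compute both terms by (3.2), using the same percolation configuration on a lattice whose mesh tends to $0$. With probability $1-o(1)$, neither the uniform point nor a point of $\tau_sb_0$ is within $\lambda^{-1/4}$ of $0$. At distances between $\lambda^{-1/2}$ and $\lambda^{-1/4}$, the vacant intervals to the left of $0$ then have one color, which we fix to be black, and those to the right are white.

By the Russo–Seymour–Welsh estimates, each dyadic half-annulus in this range contains a black path joining its two boundary intervals with probability bounded below. The endpoints of the innermost such path are independent of the Markov chain, so both are vacant with probability $\frac14+o(1)$. Using separated half-annuli, we see that with probability $1-o(1)$ some black path joins a vacant interval on the left to one on the right.

Close this path through the disc of the diagram. The resulting curve meets the link in just two points, one on an interface and one on the chord. Each bracket therefore factorizes, up to a factor $\beta$, into an inner and an outer bracket. The outer one is the same for $a_1$ and $a_2$, and the inner ones do not depend on $s$. On the exceptional event the imaginary parts are bounded. This proves (3.10).

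By rotation invariance, the second term of (3.10) equals $\dot F(VJb)/\pi$. By (3.4), $g\dot F(VJb)=-\sum_{k\ge2}\dot E_kg^k$, and at $\delta=0$ we have $\gamma=2\sqrt3\pi^2g$. This gives the stated limit at fixed $\lambda$.

Finally, substitute $\lambda=X-\gamma/X-\cdots$. By Cauchy's estimates, this changes the coefficient of $\gamma^k$ by $O\big((|X|^{-2}+|X|^{2-k})e^{|X|}\big)$. The resulting Laurent series in $X$ has no negative powers, by Proposition 3.7. ∎

### 3.6. Proof of Theorem 3.1

Write $\phi=\sum_k\gamma^k\phi_k(X)$. Each $\phi_k$ is odd, with at most simple poles on $i\pi\mathbb Z$, and it has no pole at $0$ if $k\ge1$.

Multiply (3.9) by $s_0$ and set $X_0=i\pi n$ with $n\ge1$, so that $c_2=-c_1$. With $p=-3\gamma/\pi^2$, the residue of $\phi$ at this point is
$$R_n=\frac32\Big(X_0'c_1+\frac1{\sin2v_1}-\frac1{\sin2v_2}\Big).$$
Here $X_0'^{\,2}=\pi^2(n^2-\frac43p)$, $X_1=-\frac{i\pi n}2+\frac{\sqrt3}2X_0'$ and $\sin^2v=3n^2/4p$. The partial fraction expansion of $\coth$ gives
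$$R_n=\frac{3\sqrt3}4\sum_{m\in\mathbb Z+n/2}\frac{n^2-\frac43p}{m^2+\frac34n^2-p}+\frac{3\sqrt3}2\,\frac p{3n^2-p}+\frac{\sqrt3}2\,\frac p{n^2-p}.$$
Its $\gamma^k$ coefficient $R_{n,k}$ is $O(n^{1-2k})$. Define
$$\Delta_k(X)=\phi_k(X)-\sum_{n\ge1}\frac{2X\,R_{n,k}}{X^2+\pi^2n^2}.$$
For $k=0$ we also remove the pole at $0$, and we subtract from each summand its linear Taylor term. By Proposition 3.8, $\Delta_k$ is entire, of exponential type, and polynomially bounded on $\mathbb R$.

We show by induction that $\Delta_k$ is a polynomial. Expand (3.9) at fixed $\lambda$. The coefficients of $\Sigma$ and of the subtracted series are polynomially bounded on the circles $|\lambda|=\pi(n+\frac12)$. So if $\Delta_0,\dots,\Delta_{k-1}$ are polynomials, then so is $\sum_j\Delta_k(e^{2\pi ij/3}\lambda)$.

The Borel transforms of the three terms of this sum are holomorphic off segments of three distinct lines through $0$. Hence each is holomorphic off $0$, and $\Delta_k$ has type zero. Being polynomially bounded on $\mathbb R$, it is a polynomial.

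For $k\ge4$, Proposition 3.8 shows that $\Delta_k(X)\to0$ as $X\to+\infty$. So $\Delta_k=0$, and
$$\lim_{X\to+\infty}X\phi_k(X)=2\sum_{n\ge1}R_{n,k}. \tag{3.11}$$

It remains to evaluate the sum. The coefficient of $p^k$ in $R_n$ is
$$-\sqrt3\sum_m\frac{m^2}{(m^2+\frac34n^2)^{k+1}}+\frac{3\sqrt3}{2}(3n^2)^{-k}+\frac{\sqrt3}2n^{-2k}.$$
The points $z=m+\frac{i\sqrt3}2n$ form the hexagonal lattice, and $m^2$ averages to $|z|^2/2$ over the lattice points of each circle. The sum over $n\ge1$ is therefore
$$-\frac{\sqrt3}4\Big(\sum_{z\ne0}|z|^{-2k}-6(1+3^{-k})\zeta(2k)\Big)=-3\sqrt3\,Z(k).$$
Indeed, the subtracted terms come from the lattice points on the lines of symmetry, and the remaining points lie in twelve congruent open sectors.

Combining this with (3.11), Proposition 3.8 and Lemma 3.4, we get
$$-6\sqrt3\,Z(k)\Big(-\frac3{\pi^2}\Big)^k=-30\sqrt3\,\frac{m_k}{k!}\Big(-\frac1{\sqrt3\pi^2}\Big)^k .$$
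This is (3.1). ∎

## 4. Application to Bubbles and Brownian Loops

By scaling, the height $H$ of a bubble is independent of its shape under $\mu_0^{\rm bub}$. This defines the *bubble of height $1$*, whose filling has the same law for the Brownian and the SLE$_{8/3}$ bubble. Let $\mathcal A$ be its area.

**Theorem 4.1.** *With $u_{mn}=\pi^2(m^2+mn+n^2)a/(3\sqrt3)$,*
$$\mathbb P\{\mathcal A>a\}=\frac{12}5\sum_{m>n\ge1}(2u_{mn}^2-5u_{mn}+1)\,e^{-u_{mn}} .$$

*Proof.* Rooting each loop at its lowest point gives [LW, §4]
$$\nu_L\{\mathrm{Area}>a\}=\frac1\pi\int_0^L\mu_0^{\rm bub}\{H<y,\ \mathrm{Area}>a\}\,dy .$$
The Schwarzian formula of [LW], applied to $e^{\pi z/y}$, gives $\mu_0^{\rm bub}\{H>y\}=\pi^2/(12y^2)$. Hence
$$\mathbb P\{\mathcal A>a\}=\frac6\pi\,\partial_L^2\,\nu_L\{\mathrm{Area}>a\}\Big|_{L=1}.$$
Now differentiate the formula of Theorem 3.1. ∎

Let $\chi$ be the nontrivial character modulo $3$. The Dedekind zeta function of $\mathbb Q(\sqrt{-3})$ is $\zeta(s)L(s,\chi)$, and
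$$2Z(s)=\zeta(s)L(s,\chi)-(1+3^{-s})\zeta(2s).$$

**Corollary 4.2.** *As $a\to0$ and as $a\to\infty$ respectively,*
$$\mathbb P\{\mathcal A\le a\}\sim\frac{36\cdot3^{1/4}}{5\sqrt\pi}\,a^{-5/2}e^{-\sqrt3/a},\qquad \log\mathbb P\{\mathcal A>a\}\sim-\frac{7\pi^2}{3\sqrt3}\,a .$$
*For every $s\in\mathbb C$,*
$$\mathbb E[\mathcal A^s]=\frac{12}5(2s-1)(s-1)\,\Gamma(s+1)\Big(\frac{3\sqrt3}{\pi^2}\Big)^sZ(s).$$
*In particular*
$$\mathbb E[\mathcal A]=\frac6{5\pi},\qquad \mathbb E[\mathcal A^2]=\frac{162\,L(2,\chi)}{5\pi^2}-\frac{12}5 .$$

*Proof.* The upper tail comes from the term $(m,n)=(2,1)$. For the lower tail, apply Poisson summation to the right side of
$$\sum_{m>n\ge1}e^{-t(m^2+mn+n^2)}=\frac1{12}\sum_{m,n\in\mathbb Z}e^{-t(m^2+mn+n^2)}-\frac14\sum_{n\in\mathbb Z}\big(e^{-tn^2}+e^{-3tn^2}\big)+\frac5{12}.$$
The moment formula follows by termwise integration for $\operatorname{Re}s>1$. The two tail estimates show that $\mathbb E[\mathcal A^s]$ is entire, so the formula holds for all $s$. ∎

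*Remark.* The ratio $\mathbb E[\mathcal A^2]/\mathbb E[\mathcal A]^2$ is about $1.130$, whereas the Airy value is $10/(3\pi)\approx1.061$. So no multiple of $\mathcal A$ is Airy distributed.

**Corollary 4.3.** *Let $A_1$ and $H_1$ be the filled area and the height of the planar Brownian loop of duration $1$. For every measurable $\varphi\ge0$,*
$$\mathbb E\big[H_1^2\,\varphi(A_1/H_1^2)\big]=\frac{\pi^2}6\,\mathbb E[\varphi(\mathcal A)].$$
*In particular $\mathbb E[A_1^sH_1^{2-2s}]=\frac{\pi^2}6\,\mathbb E[\mathcal A^s]$ for all $s$.*

*Proof.* Integrate $\varphi(\mathrm{Area}/H^2)1_{\{H>1\}}$ against $\mu$, per unit area of the plane. Decomposing by duration, which has density $dT/(2\pi T^2)$, gives $\frac1{2\pi}\mathbb E[H_1^2\varphi(A_1/H_1^2)]$. Decomposing by the lowest point gives $\frac\pi{12}\mathbb E[\varphi(\mathcal A)]$. ∎

*Remark.* Theorem 3.1 was deduced from the moments of order at least $4$, so the low moments provide two checks. At $s=0$ the formula of Corollary 4.2 gives total mass $1$. At $s=1$, Corollary 4.3 gives $\mathbb E[A_1]=\pi/5$, which is the theorem of [GT].
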